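# Batchelor's law mode by mode, and the limiting decay rate of a passive scalar, for renewing random flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a class of smooth, statistically homogeneous renewing flows that contains Pierrehumbert's sine flow, we prove Batchelor's law for each individual Fourier mode, with the exact constant and uniformly in the diffusivity. We also determine the zero-diffusivity limit of the decay rate of the mean scalar variance.

## 1. Introduction

A scalar stirred by a smooth chaotic flow is drawn into ever finer filaments until diffusion erases them. There are two classical predictions about this process for small diffusivity $\kappa$.

The first is Batchelor's law of 1959 [Ba]. If variance is supplied at large scales at rate $\chi$, the spectrum at wave numbers $1\ll|k|\ll\kappa^{-1/2}$ should be $\chi/(\lambda|k|)$, where $\lambda$ is the compression rate of the flow. On a $d$-dimensional torus, each Fourier mode should thus carry variance of order $|k|^{-d}$.

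Bedrossian, Blumenthal and Punshon-Smith [BBP] proved a cumulative version: the variance in $|k|\le N$ is comparable to $\ln N$. Cooperman and Rowan [CR] obtained lower bounds for sums over annuli of constant width. These results determine neither the constant nor the variance of any one mode. As far as we know, the law for individual modes has remained open, even for the standard sine flow model.

The second prediction concerns an unforced scalar. Its variance should decay at a rate that has a finite positive limit as $\kappa\to0$. Haynes and Vanneste [HV] argued, by formal asymptotics and numerics, that this limit is set either by the statistics of stretching or by a large-scale eigenmode. In the first case they found a correction of order $1/\ln^2\kappa$.

In this paper we prove both predictions for homogeneous renewing flows. The method comes from the work of Goverse, Homburg and Lamb [GHL] on random circle maps, which builds on Baxendale and Stroock [BS]. They compare the Koopman operator of the two-point motion with its linearization at the diagonal, and turn eigenfunctions of twisted operators into sub- and supermartingales. We apply this comparison after a Fourier transform, which sends the diagonal to infinite wave number.

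### 1.1. Main results

Let $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, $d\ge2$, carry normalized Lebesgue measure. Write $\mathbb Z^d_*=\mathbb Z^d\setminus\{0\}$ and $\bar\xi=\xi/|\xi|$. A *renewing flow* is a divergence-free field
$$u(n-1+t,x)=u_{\omega_n}(t,x),\qquad t\in[0,1),$$
with i.i.d. parameters $\omega_n$. Our Hypotheses (H1)–(H4), stated in Section 2.1, ask for smoothness, statistical homogeneity and non-degenerate dependence on $\omega$.

Consider
$$d\theta+u\cdot\nabla\theta\,dt=\kappa\Delta\theta\,dt+b\,dW_t. \tag{1.1}$$
Here $b$ is smooth with mean zero, $W$ is a Brownian motion independent of $u$, and $\chi=\|b\|_{L^2}^2$. Starting from $\theta(0)=0$, the stationary spectrum is
$$G_\kappa(k)=\lim_{n\to\infty}\mathbb E|\hat\theta(n,k)|^2 .$$

Let $g_\omega$ be the inverse of the time-one map of $u_\omega$. Put $A_\omega=Dg_\omega(0)$ and $B_n=A_{\omega_n}^T\cdots A_{\omega_1}^T$. The moment Lyapunov function is
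$$\Lambda(q)=\lim_{n\to\infty}\frac1n\ln\mathbb E|B_n\xi|^q .$$
By Proposition 3.1, $\lambda=\Lambda'(0)$ is positive. It is the top Lyapunov exponent of the backward flow. Moreover, the directions $\overline{B_n\xi}$ have a smooth positive stationary probability density $\nu$ on the unit sphere.

**Theorem 1.1 (Batchelor's law).** *Assume (H1)–(H4). There are $\delta,\kappa_0,C>0$ such that the following hold for all $\kappa\in[0,\kappa_0]$ and $k\in\mathbb Z^d_*$.*

1. **Convective range:**
$$\Big|\,|k|^dG_\kappa(k)-\frac{\chi}{\lambda}\,\nu(\bar k)\Big|\le C\big(|k|^{-\delta}+\sqrt\kappa\,|k|\big).$$
2. **Dissipation range:** *for every $j\in\mathbb N$ there is $C_j$, independent of $\kappa$ and $k$, such that $G_\kappa(k)\le C_j|k|^{-d}(\kappa|k|^2)^{-j}$ whenever $\kappa|k|^2\ge1$.*

In particular, for each $a>1$ the variance in $N\le|k|<aN$ tends to $(\chi/\lambda)\ln a$ as $N\to\infty$ with $\kappa N^2\to0$.

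Now take $b=0$, allow complex initial data of mean zero, and define
$$\rho_\kappa=\lim_{n\to\infty}\ \sup_{\|\theta(0)\|_{L^2}=1}\big(\mathbb E\|\theta(n)\|_{L^2}^2\big)^{1/n}.$$
The function $\Lambda$ has a unique minimizer $q_*\in(-d,0)$. Put $\rho_*=e^{\Lambda(q_*)}$ and $\sigma^2=\Lambda''(q_*)>0$.

A *global mode* with multiplier $\rho\ge\rho_*$ is a non-zero function $V$ on $\mathbb Z^d_*$ with $0\le V(k)\le C|k|^{q_*}$ such that, for $\kappa=0$ and all initial data,
$$\mathbb E\sum_kV(k)|\hat\theta(1,k)|^2=\rho\sum_kV(k)|\hat\theta(0,k)|^2 .$$
Let $\mathcal E$ be the set of these multipliers.

**Theorem 1.2 (Decay rate).** *Assume (H1)–(H3). Then $\lim_{\kappa\to0}\rho_\kappa$ exists and lies in $[\rho_*,1)$.*

1. **Local control:** *if $\mathcal E=\emptyset$, then*
$$\ln\rho_\kappa=\Lambda(q_*)-\frac{2\pi^2\sigma^2+o(1)}{\ln^2\kappa}.$$
2. **Global control:** *if $\mathcal E\ne\emptyset$, then $\mathcal E$ has a largest element and $\rho_\kappa\to\max\mathcal E$.*

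**Example 1.3.** Pierrehumbert's sine flow [Pi] on $\mathbb T^2$ has an amplitude $\alpha>0$ and independent uniform phases $\omega=(\omega',\omega'')$:
$$u_\omega=\big(2\alpha\sin(x_2-\omega'),\,0\big)\ \text{ for }t<\tfrac12,\qquad u_\omega=\big(0,\,2\alpha\sin(x_1-\omega'')\big)\ \text{ for }t\ge\tfrac12 .$$
Both theorems apply for every $\alpha>0$; see Example 2.1.

### 1.2. Context

Kraichnan [Kr] derived Batchelor's spectrum for an isotropic velocity that is white in time, where the correlation function solves an explicit equation. The cumulative law in [BBP] is deduced from exponential mixing that is uniform in $\kappa$. For the sine flow, exponential mixing is due to Blumenthal, Coti Zelati and Gvalani [BCG], and uniformity in $\kappa$ to Cooperman, Iyer and Son [CIS]. Liss and Mattingly [LM] proved a cumulative law in a deterministic setting. DeWitt and Dolgopyat [DD] used the cotangent cocycle to obtain an essential spectral gap for random conservative maps, an idea close to our Proposition 3.4.

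The value $\rho_*$ goes back to the stretching theories of [AFOG, BF]. The competition with large-scale modes is discussed in [HV, TAO]. Describing the mean spectrum of a homogeneous flow by a transfer of variance between wave numbers is standard in that literature.

Our results have three limitations:

- They do not cover the stochastic Navier–Stokes velocities treated in [BBP], which are not renewing.
- They concern expectations. Almost sure decay rates, studied for instance in [HPRY], are a different problem.
- Example 5.4 exhibits global control, but we give no rigorous example of local control. For this there is numerical evidence in [HV].

### 1.3. Organization of the paper

Section 2 states the hypotheses and outlines the proof. Section 3 develops the operator estimates. Theorem 1.1 is proved in Section 4 and Theorem 1.2 in Section 5.

## 2. Setting and strategy of the proof

Constants may depend on the flow, on $b$ and on fixed exponents, but not on $\kappa$, $k$ or $n$.

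### 2.1. Hypotheses

The parameter $\omega$ has a positive probability density on $\Omega$, which is a torus or an open subset of a Euclidean space.

**(H1)** The field $u_\omega(t,x)$ is divergence free, measurable in $t$ and smooth in $(\omega,x)$. It is uniformly bounded, and so is each of its derivatives in $(\omega,x)$.

**(H2)** For each $a\in\mathbb T^d$, the field $u_\omega(\cdot,\cdot+a)$ has the same law as $u_\omega$.

The two-point motion is then described by the separation map
$$s_\omega(r)=g_\omega(r)-g_\omega(0),$$
because $g_\omega(x+\cdot)-g_\omega(x)$ has the law of $s_\omega$ for every $x$. For $\boldsymbol\omega\in\Omega^m$ write $s_{\boldsymbol\omega}=s_{\omega_m}\circ\dots\circ s_{\omega_1}$ and $A_{\boldsymbol\omega}=Ds_{\boldsymbol\omega}(0)$.

**(H3)** For some $m$, the map $\boldsymbol\omega\mapsto A_{\boldsymbol\omega}\in SL(d,\mathbb R)$ is a submersion at almost every point, and also at some point where $A_{\boldsymbol\omega}=I$.

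**(H4)** For the same $m$ and every $r\ne0$, the map $\boldsymbol\omega\mapsto s_{\boldsymbol\omega}(r)\in\mathbb T^d$ is a submersion at almost every point.

**Example 2.1.** The sine flow clearly satisfies (H1) and (H2). Use the coordinates $\psi_1=\omega''$ and $\psi_2=\omega'-\alpha\sin\omega''$ on the torus of phases. Then $s_\omega$ consists of the two successive shears
$$r_2\mapsto r_2-2\alpha\sin\tfrac{r_1}2\cos(\tfrac{r_1}2-\psi_1),\qquad r_1\mapsto r_1-2\alpha\sin\tfrac{r_2}2\cos(\tfrac{r_2}2-\psi_2).$$
Take $m=2$. By analyticity it is enough to find one suitable point for each hypothesis.

Let $X(a)=I+aE_{12}$, where $E_{ij}$ are the matrix units. Then $A_{\boldsymbol\omega}=X(a_4)X(a_3)^TX(a_2)X(a_1)^T$ with $a_i=-\alpha\cos\psi_i$. At $a_1=a_3=0$ and $a_4=-a_2\in(0,\alpha)$ this product is $I$. Its partial derivatives there include $E_{21}$, $E_{12}$ and $X(a_4)E_{21}X(a_4)^{-1}$, which span $\mathfrak{sl}_2$. This gives (H3).

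Given $r\ne0$, choose the first two phases so that both coordinates become non-zero. Choose the last two at zeros of the respective cosines. The derivative in the last two phases is then triangular and invertible. This gives (H4). ∎

### 2.2. The spectrum as a Markov chain

Let $S^t_\kappa$ be the solution operator over $[t,1]$ of the unforced equation with field $u_\omega$, acting on mean-zero functions. Put $S_\kappa=S^0_\kappa$ and $e_k(x)=e^{ik\cdot x}$. For $k,l\in\mathbb Z^d_*$ define
$$p_\kappa(k,l)=\mathbb E|\langle S_\kappa e_k,e_l\rangle|^2,\qquad \beta_\kappa(k)=\int_0^1\mathbb E|\langle S^t_\kappa b,e_k\rangle|^2dt .$$
We write $ph(k)=\sum_lp(k,l)h(l)$, and $p^*$ for the transpose of $p$. The matrices $p_\kappa,p_\kappa^*$ are substochastic, $p_0,p_0^*$ are stochastic, and $\sum_k\beta_0(k)=\chi$.

Translating the field by $a$ multiplies $\langle S_\kappa e_k,e_l\rangle$ by $e^{i(l-k)\cdot a}$. By (H2), these coefficients are therefore orthogonal in $L^2(\mathbb P)$ for fixed $l$ and distinct $k$. Given the velocity and the past, the forcing over one period is centred. Hence $M_n(k)=\mathbb E|\hat\theta(n,k)|^2$ satisfies
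$$M_{n+1}=p_\kappa^*M_n+\beta_\kappa,\qquad\text{so that}\qquad G_\kappa=\sum_{n\ge0}(p^*_\kappa)^n\beta_\kappa . \tag{2.1}$$
For the same reason, $\rho_\kappa$ is the spectral radius of $p_\kappa$ on $\ell^\infty(\mathbb Z_*^d)$, and a global mode is a solution of $p_0V=\rho V$.

The adjoint $S_\kappa^*$ is the solution operator for the field $-u_\omega(1-t,x)$, which also satisfies (H1) and (H2). Its matrix $D(g_\omega^{-1})(0)$ has the law of $A_\omega^{-1}$. To see this, evaluate the derivative at a uniformly distributed point and use that $g_\omega$ preserves volume. So estimates for $p_\kappa$ that use only (H1) and (H2) hold for $p^*_\kappa$, with $A$ replaced by $A^{-1}$.

Write $w_q(k)=|k|^q$.

**Lemma 2.2.** *For $q\in\mathbb R$, $j\in\mathbb N$ and $\kappa\in[0,1]$,*
$$p_\kappa w_q\le Cw_q,\qquad |p_\kappa-p_0|\,w_q\le C\kappa\,w_{q+2},\qquad \kappa^j\,p_\kappa w_q\le Cw_{q-2j}. \tag{2.2}$$
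*The same holds for $p_\kappa^*$. Moreover $\beta_\kappa\le Cw_q$ and $|\beta_\kappa-\beta_0|\le C\kappa w_q$.*

*Proof.* Since $u$ is smooth and divergence free, the usual commutator estimate gives, for every real $s$,
$$\tfrac d{dt}\|\theta\|_{H^s}^2+2\kappa\|\theta\|^2_{H^{s+1}}\le C\|\theta\|^2_{H^s}.$$
Thus $S^t_\kappa$ is uniformly bounded on $H^s$. Duhamel's formula gives $\|(S^t_\kappa-S^t_0)\theta\|_{H^s}\le C\kappa\|\theta\|_{H^{s+2}}$. Integrating over $j$ consecutive subintervals gives $\kappa^{j/2}\|S_\kappa\theta\|_{H^s}\le C\|\theta\|_{H^{s-j}}$.

Apply these bounds to $e_k$ with $s=q/2$, and to $b$ with $s$ large. For the differences use $\big||a|^2-|a'|^2\big|\le|a-a'|(|a|+|a'|)$ and the Cauchy–Schwarz inequality. ∎

### 2.3. Strategy of the proof

By (2.1), $G_\kappa$ is the Green function of a Markov chain on wave numbers. For $1\ll|k|\ll\kappa^{-1/2}$ this chain moves like $k\mapsto A^Tk$. Thus $\ln|k|$ is approximately a random walk with drift $\lambda$, and a renewal argument gives the averages of $G_0$ over regions of size comparable to $|k|$.

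To reach single modes we return to the two-point motion. There the noise regularizes the correlation function at every scale near the diagonal. This shows that $G_0$ varies slowly from one mode to the next. A supermartingale for the transposed chain then compares $G_\kappa$ with $G_0$.

Twisting by $|k|^{q_*}$ removes the drift. Theorem 1.2 becomes a statement about a centred walk in a strip of width $\frac12\ln(1/\kappa)$.

## 3. Koopman operators

We use the Krein–Rutman theorem [De, §19.5] in two forms.

- A compact positive operator on $\ell^\infty$ with positive spectral radius has that radius as an eigenvalue, with a non-negative eigenvector.
- Suppose a compact operator on $C^j(\mathbb S^{d-1})$ maps non-zero non-negative functions to strictly positive ones. Then its spectral radius is an algebraically simple eigenvalue with a positive eigenfunction, and all other spectral values have smaller modulus.

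Fix $M=d+3$.

### 3.1. Twisted operators and the moment Lyapunov function

For functions on $\mathbb R^d\setminus\{0\}$ define
$$\mathcal Lh(\xi)=\mathbb E\,h(A^T\xi),\qquad\mathcal L^*h(\xi)=\mathbb E\,h\big((A^T)^{-1}\xi\big).$$
The operator $\mathcal L$ preserves the functions $|\xi|^z\varphi(\bar\xi)$ that are homogeneous of degree $z\in\mathbb C$. Its action on $\varphi$ is the twisted operator
$$P_z\varphi(\xi)=\mathbb E\big[|A^T\xi|^z\varphi(\overline{A^T\xi})\big],\qquad|\xi|=1 .$$

By (H3), $B_m$ has a compactly supported density on $SL(d,\mathbb R)$, positive almost everywhere on a neighbourhood $O$ of $I$. Write this density as a smooth function plus a remainder of $L^1$ norm at most $\varepsilon$, both supported in a fixed compact set. Accordingly,
$$\mathcal L^m=\mathcal K+\mathcal R. \tag{3.1}$$
Since $B\mapsto B\xi$ is a submersion, $\mathcal K$ is an integral operator with a smooth kernel $\mathcal K(\xi,\eta)$, which vanishes unless $|\eta|\asymp|\xi|$.

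**Proposition 3.1.** *Let $q\in\mathbb R$.*

1. *$P_q$ has the simple dominant eigenvalue $e^{\Lambda(q)}$, with a smooth positive eigenfunction $\varphi_q$. Both extend holomorphically to complex $z$ near $q$, and $h_z(\xi)=|\xi|^z\varphi_z(\bar\xi)$ satisfies $\mathcal Lh_z=e^{\Lambda(z)}h_z$.*
2. *There is a smooth positive $h^*_q$, homogeneous of degree $-d-q$, with $\mathcal L^*h_q^*=e^{\Lambda(q)}h^*_q$. The normalized restriction $\nu$ of $h_0^*$ to the sphere is stationary for $P_0$.*
3. *$\Lambda''>0$ and $\Lambda(0)=\Lambda(-d)=0$. Hence $\lambda>0$ and $\Lambda<0$ on $(-d,0)$.*

*Proof.* (1) On $C^j(\mathbb S^{d-1})$, the operator induced by $\mathcal K$ is compact and the one induced by $\mathcal R$ has norm at most $C_{j,z}\varepsilon$. So $P_z^m$ is compact for all $j$ and $z$.

The group $SL(d,\mathbb R)$ is connected, so $O^n\supset SO(d)$ for large $n$. For such $n$, the operator $P_q^{mn}$ maps non-zero non-negative functions to positive ones. The Krein–Rutman theorem applies to this power on every $C^j$, and its conclusions pass to $P_q$. As $\varphi_q$ is bounded above and below, the eigenvalue is $e^{\Lambda(q)}$. The holomorphic extension follows from perturbation theory for a simple isolated eigenvalue.

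(2) The same argument applies to $\mathcal L^*$. If $h$ and $h^*$ are homogeneous of degrees $q$ and $-d-q$, then $\int_{\mathbb S^{d-1}}hh^*$ is invariant under $SL(d,\mathbb R)$. Hence $\mathcal L$ and $\mathcal L^*$ are adjoint for this pairing. Pairing the two positive eigenfunctions shows that their eigenvalues agree. For $q=0$, adjointness is the stationarity of $\nu$.

(3) The identities $\mathcal L1=1$ and $\mathcal L^*1=1$ give $\Lambda(0)=\Lambda(-d)=0$. Put
$$\Psi=\ln h_q(B_m\xi)-\ln h_q(\xi)-m\Lambda(q),$$
so that $\mathbb Ee^\Psi=1$. Differentiate this identity twice in $q$, and then take for $\xi$ a minimum point of $\partial_q^2\ln\varphi_q$. This gives
$$m\Lambda''(q)\ge\mathbb E\big[e^\Psi(\partial_q\Psi)^2\big].$$
Now $\partial_q\Psi$ is $\ln|B_m\xi|$ plus a function of the direction of $B_m\xi$. Since $B_m\xi$ has a density, the right side is positive. ∎

Differentiating $\mathcal L^nh_q=e^{n\Lambda(q)}h_q$ at $q=0$ gives $\mathbb E\ln|B_n\xi|=n\lambda+O(1)$ for all unit $\xi$. So $\lambda$ is the top Lyapunov exponent, as claimed in Section 1.1.

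### 3.2. The linearized operator

We need a renewal theorem that controls derivatives. The proof follows the classical route through the Mellin transform; see [GL] for renewal theory of matrix products.

**Proposition 3.2.** *There is $\delta_0\in(0,\frac14]$ with the following property. Let $H$ be smooth and supported in $\{\frac12<|\xi|<2\}$. Put $\|H\|=\|H\|_{C^{2M+2}}$ and*
$$c_H=\frac1\lambda\int H(\xi)\,\nu(\bar\xi)\,|\xi|^{-d}\,d\xi .$$
*Then $U-\mathcal LU=H$ has a solution such that, for $j\le M$ and all $\xi\ne0$,*
$$|D^jU(\xi)|\le C\|H\|\,|\xi|^{-\delta_0-j},\qquad|D^j(U-c_H)(\xi)|\le C\|H\|\,|\xi|^{\delta_0-j}.$$

*Proof.* On functions that are homogeneous of degree $z$, with $|\operatorname{Re}z|\le1$, use the norm
$$\|h\|_{(z)}=\sum_{j\le M}(1+|z|)^{-j}\sup_{|\xi|=1}|D^jh(\xi)| .$$
We study $(I-\mathcal L)^{-1}$ on these spaces in three regions.

*Large $|\operatorname{Im}z|$.* The maps $h\mapsto h(B\,\cdot)$ are bounded uniformly in $z$ and in $B$ from a compact set. Fix $\varepsilon$ in (3.1) so that $\|\mathcal R\|_{(z)}\le\frac14$. In polar coordinates,
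$$D^j\mathcal Kh(\xi)=\int_{\mathbb S^{d-1}}h(\eta)\int_0^\infty D^j_\xi\mathcal K(\xi,a\eta)\,a^{z+d-1}\,da\,d\eta .$$
One integration by parts in $a$ gives $\|\mathcal K\|_{(z)}\le C/|\operatorname{Im}z|$. So $\|\mathcal L^m\|_{(z)}\le\frac12$ for large $|\operatorname{Im}z|$, and $(I-\mathcal L)^{-1}$ is uniformly bounded there.

*The points $z=it$, $t\neq0$.* Since $P_{it}^m$ is compact, it suffices to exclude a non-zero solution of $P_{it}\varphi=\varphi$. Such a solution satisfies $|\varphi|\le P_0^{mn}|\varphi|$, so $|\varphi|$ is constant by strict positivity. Equality in the triangle inequality then shows that $h=|\xi|^{it}\varphi(\bar\xi)$ satisfies $h(B_m\xi)=h(\xi)$ almost surely. The density of $B_m\xi$ is positive near $\xi$, so $h$ is locally constant. This is impossible for $t\ne0$.

*Near $z=0$.* Proposition 3.1 shows that $(I-P_z)^{-1}+\Pi/(\lambda z)$ is holomorphic, where $\Pi\varphi=\int\varphi\nu$.

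Consequently, for some $\delta_0\in(0,\frac14]$, the only singularity of $(I-\mathcal L)^{-1}$ in $|\operatorname{Re}z|\le\delta_0$ is this simple pole. The inverse is uniformly bounded on the part of the strip where $|z|\ge\delta_0$.

The Mellin transform $H_z(\xi)=\int_0^\infty H(a\xi)a^{-z-1}da$ is entire in $z$ and homogeneous of degree $z$. Integration by parts gives $\|H_z\|_{(z)}\le C\|H\|(1+|z|)^{-M-2}$. Define
$$U=\frac1{2\pi i}\int_{\operatorname{Re}z=-\delta_0}(I-\mathcal L)^{-1}H_z\,dz .$$
Mellin inversion gives $U-\mathcal LU=H$, and the first bound follows from homogeneity. Moving the contour to $\operatorname{Re}z=\delta_0$ produces the term $\Pi H_0/\lambda=c_H$ and gives the second bound. ∎

### 3.3. The two-point Koopman operator

Define $P_{(2)}f(r)=\mathbb Ef(s_\omega(r))$. Computing the autocorrelation of $e_k\circ g_\omega$ by Parseval's identity, and using (H2), we find
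$$P_{(2)}e_k=\sum_lp_0(k,l)\,e_l . \tag{3.2}$$
Thus $P_{(2)}$ acts on Fourier coefficients as $p_0^*$.

Choose $K$, depending only on $\sup|\nabla u|$, such that the singular values of $A$ and $A^{-1}$ lie in $[2/K,K/2]$. Set
$$\|h\|_q=\max_{j\le M}\ \sup_{|\xi|\ge1/K}|\xi|^{j-q}|D^jh(\xi)| .$$
The next lemma is the Fourier counterpart of the comparison with the linearized operator in [GHL].

**Lemma 3.3.** *For $q\in\mathbb R$, $\kappa\in[0,1]$ and $k\in\mathbb Z^d_*$,*
$$|p_\kappa h(k)-\mathcal Lh(k)|\le C\|h\|_q|k|^q\big(|k|^{-1/2}+\kappa|k|^2\big). \tag{3.3}$$
*If $h\ge0$ on $\mathbb Z^d_*$, then also*
$$p_\kappa h(k)\le\mathcal Lh(k)+C\|h\|_q|k|^q\big(|k|^{-1/2}+\sqrt\kappa\big). \tag{3.4}$$
*The same holds for $p^*_\kappa$ and $\mathcal L^*$.*

*Proof.* First let $\kappa=0$. Take a smooth $\zeta$ with values in $[0,1]$, supported in $\{1/K\le|\xi|\le K\}$ and equal to one on $\{2/K\le|\xi|\le K/2\}$. Put $\zeta_k=\zeta(\cdot/|k|)$ and write $h\zeta_k(\xi)=\int_{\mathbb R^d}F(r)e^{i\xi\cdot r}dr$. By scaling, and since $M=d+3$,
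$$\int|F(r)||r|^2dr\le C\|h\|_q|k|^{q-2}.$$
The lift of $s_\omega$ to $\mathbb R^d$ satisfies $|s_\omega(r)-A_\omega r|\le C|r|^2$. By (3.2),
$$|p_0(h\zeta_k)(k)-\mathcal Lh(k)|=\Big|\int F(r)\,\mathbb E\big[e^{ik\cdot s_\omega(r)}-e^{ik\cdot A_\omega r}\big]dr\Big|\le C\|h\|_q|k|^{q-1}.$$
Taking $h=1$ gives $p_0(1-\zeta_k)(k)\le C/|k|$. The Cauchy–Schwarz inequality and (2.2) then give
$$p_0\big(|h|(1-\zeta_k)\big)(k)\le C\|h\|_q|k|^{q-1/2}.$$
This proves (3.3) for $\kappa=0$, and (2.2) extends it to $\kappa>0$.

For (3.4) we use the stochastic representation of diffusion. Let $\tilde W$ be an independent Brownian motion in $\mathbb R^d$, and put $\tilde u(t,x)=u_\omega(t,x+\sqrt{2\kappa}\,\tilde W_t)$. Let $\tilde S$ be the pure transport operator of $\tilde u$. By Itô's formula,
$$S_\kappa\theta(x)=\mathbb E_{\tilde W}\big[(\tilde S\theta)(x-\sqrt{2\kappa}\,\tilde W_1)\big].$$
Jensen's inequality gives $p_\kappa(k,l)\le\mathbb E|\langle\tilde Se_k,e_l\rangle|^2$.

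For each path $\tilde W$, the field $\tilde u$ is homogeneous and obeys the same spatial bounds as $u$. So the case $\kappa=0$ applies to it. By Gronwall's inequality its matrix differs from $A_\omega$ by at most $C\sqrt\kappa\sup_{t\le1}|\tilde W_t|$. Averaging over $\tilde W$ gives (3.4). ∎

**Proposition 3.4.** *For $\varepsilon\in(0,d)$ there are $\vartheta<1$ and $C$ such that, for all sufficiently small $\kappa\ge0$ and all $n$,*
$$p_\kappa^nw_{-\varepsilon}\le C\vartheta^nw_{-\varepsilon},\qquad(p^*_\kappa)^nw_{\varepsilon-d}\le C\vartheta^nw_{\varepsilon-d}.$$

*Proof.* We first show that $p_0(k,\cdot)$ has infinite support for every $k$. Otherwise $e_k\circ g_\omega$ is almost surely a trigonometric polynomial of modulus one. Comparing its lexicographically highest and lowest frequencies shows that it is a multiple of a single character. That character is $e_k$, because $g_\omega$ is isotopic to the identity. Hence $A_\omega^Tk=k$ almost surely, contradicting (H3).

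Let $h=h_{-\varepsilon}$. Since $\Lambda(-\varepsilon)<0$, estimate (3.4) gives $R$ and $\vartheta_1<1$ such that $p_\kappa h\le\vartheta_1h$ on $|k|>R$ for small $\kappa$. Put $v=\min_{|k|\le R}h(k)$ and $V=\min(h,v)$.

If $h(k)<v$, then $|k|>R$, and so $p_\kappa V(k)\le\vartheta_1V(k)$. The remaining $k$ form a finite set. On it, the first paragraph gives $p_0V<v=V$. By (2.2), the bound $p_\kappa V\le\vartheta_2V$ holds there for some $\vartheta_2<1$ and all small $\kappa$. Since $V\asymp w_{-\varepsilon}$, the first estimate follows.

The second is proved in the same way, with $h^*_{-\varepsilon}$ in place of $h_{-\varepsilon}$. ∎

The last estimate is of Doeblin–Fortet type, and it is the only place where (H4) is used. Fix $\varepsilon\in(0,1)$, and let $|r|$ denote the distance to $0$ in $\mathbb T^d$. Set
$$[f]_j=\sup_{r\ne0}|r|^{j+\varepsilon}|D^jf(r)|,\qquad|f|_*=\sum_{k\neq0}|\hat f(k)|\,|k|^{-\varepsilon}.$$

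**Lemma 3.5.** *For each $J$ there are $\tau\in(0,1]$ and $C$ such that the norm $|||f|||=\sum_{j\le J}\tau^j[f]_j$ satisfies*
$$|||P_{(2)}^mf|||\le\tfrac12|||f|||+C|f|_*$$
*for all smooth $f$ on $\mathbb T^d$ with mean zero.*

*Proof.* Compactify $\mathbb T^d\setminus\{0\}$ to a manifold $Z$ with boundary by attaching the sphere of directions at $0$. Near the boundary use coordinates $z=(a,v)$, where $r=av$, $a\ge0$ and $|v|=1$. There put
$$F(\boldsymbol\omega,z)=a^{-1}s_{\boldsymbol\omega}(av)=\int_0^1Ds_{\boldsymbol\omega}(tav)v\,dt .$$
This is smooth up to $a=0$, where it equals $A_{\boldsymbol\omega}v$. In charts away from the boundary put $F(\boldsymbol\omega,r)=s_{\boldsymbol\omega}(r)$. By (H3) and (H4), for each $z\in Z$ the map $F(\cdot,z)$ is a submersion on an open set of full measure.

Let $\mu$ be the density of $\boldsymbol\omega$, and let $\eta>0$. For each $z$ choose a smooth $\mu_z$, compactly supported in that open set, with $\|\mu-\mu_z\|_{L^1}<\eta$. Then $F(\cdot,z')$ is a submersion on the support of $\mu_z$ for all $z'$ near $z$. A finite smooth partition of unity $(\psi_i)$ on $Z$, subordinate to these neighbourhoods, gives
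$$P^m_{(2)}f=\sum_i\psi_i\int f\circ s_{\boldsymbol\omega}\;\mu_i\,d\boldsymbol\omega+\sum_i\psi_i\int f\circ s_{\boldsymbol\omega}\;(\mu-\mu_i)\,d\boldsymbol\omega=:\mathsf Kf+\mathsf Rf .$$

*The remainder.* We have $|s_{\boldsymbol\omega}(r)|\asymp|r|$, and the derivatives of $s_{\boldsymbol\omega}$ are uniformly bounded. Hence $[f\circ s_{\boldsymbol\omega}]_j\le C\sum_{i\le j}[f]_i$. Also $|D^j\psi_i|\le C_\eta|r|^{-j}$. By Leibniz's rule, and since $\sum\psi_i=1$,
$$[\mathsf Rf]_j\le C\eta\sum_{i\le j}[f]_i+C_\eta\sum_{i<j}[f]_i ,$$
with $C$ independent of $\eta$. Therefore $|||\mathsf Rf|||\le(J+1)(C\eta+C_\eta\tau)|||f|||$. Choose first $\eta$ and then $\tau$ to make this factor at most $\frac12$.

*The smooth part.* The image of $\mu_i\,d\boldsymbol\omega$ under $F(\cdot,z)$ has a density $m_i(z,y)$ that is smooth in $(z,y)$ and compactly supported in $y$. In a boundary chart, the corresponding term of $\mathsf Ke_k$ is
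$$\psi_i(z)\int e^{iak\cdot y}m_i(z,y)\,dy .$$
This expression and its derivatives with respect to $a\partial_a$ and $v$ are bounded by $C(1+a|k|)^{-1}\le C(a|k|)^{-\varepsilon}$. In the other charts all derivatives are $O(|k|^{-1})$. Thus $[\mathsf Ke_k]_j\le C|k|^{-\varepsilon}$, and summing over $k$ gives $|||\mathsf Kf|||\le C|f|_*$. ∎

## 4. The stationary spectrum

By (2.1) and Proposition 3.4,
$$\sum_kG_0(k)|k|^{-\varepsilon}<\infty\qquad\text{for every }\varepsilon>0. \tag{4.1}$$

### 4.1. Averages over many modes

**Proposition 4.1.** *For $H$ as in Proposition 3.2 and $N\ge1$,*
$$\Big|\sum_kG_0(k)H(k/N)-\chi c_H\Big|\le C\|H\|N^{-\delta_0}.$$

*Proof.* Let $U_N=U(\cdot/N)$, so that $H(\cdot/N)=U_N-\mathcal LU_N$. We have $G_0-p_0^*G_0=\beta_0$ and $|U_N|\le C\|H\|N^{\delta_0}w_{-\delta_0}$. By (4.1) and (2.2) we may therefore rearrange the sum:
$$\sum_kG_0(k)H(k/N)=\sum_k\beta_0(k)U_N(k)+\sum_kG_0(k)\,(p_0-\mathcal L)U_N(k).$$
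Proposition 3.2 gives $\|U_N-c_H\|_{\delta_0}\le C\|H\|N^{-\delta_0}$. Hence the first sum is $\chi c_H+O(\|H\|N^{-\delta_0})$.

The operator $p_0-\mathcal L$ annihilates constants. So (3.3) gives
$$|(p_0-\mathcal L)U_N(k)|\le C\|H\|N^{-\delta_0}|k|^{\delta_0-1/2}.$$
Since $\delta_0\le\frac14$, the second sum is $O(\|H\|N^{-\delta_0})$ by (4.1). ∎

### 4.2. Neighbouring modes

**Proposition 4.2.** *For every $\varepsilon\in(0,1)$ and all $k,k'\in\mathbb Z^d_*$ with $|k-k'|=1$,*
$$|G_0(k)-G_0(k')|\le C_\varepsilon|k|^{-d-1+\varepsilon}.$$

*Proof.* Put $f_0=\sum_k\beta_0(k)e_k$ and $f_n=P_{(2)}^nf_0$. These functions are smooth with mean zero. By (3.2), the Fourier coefficients of $f_n$ are $(p_0^*)^n\beta_0$. Proposition 3.4 gives $|f_n|_*\le C\vartheta^n$. Lemma 3.5 with $J=d+2$ then gives
$$|||f_{n+m}|||\le\tfrac12|||f_n|||+C\vartheta^n .$$
So $f=\sum_nf_n$ converges in this norm, and hence in $L^1$. Its Fourier coefficients are $G_0(k)$.

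The function $\tilde f(r)=(e^{i(k-k')\cdot r}-1)f(r)$ has $k$-th Fourier coefficient $G_0(k')-G_0(k)$. It satisfies $|D^j\tilde f(r)|\le C|r|^{1-\varepsilon-j}$ for $j\le d+2$.

Split $\tilde f$ by a smooth cutoff at $|r|\asymp1/|k|$. The inner part has $L^1$ norm at most $C|k|^{-d-1+\varepsilon}$. After $d+2$ integrations by parts, the outer part contributes at most
$$C|k|^{-d-2}\int_{|r|\ge c/|k|}|r|^{-1-\varepsilon-d}\,dr\le C|k|^{-d-1+\varepsilon}.\qquad∎$$

### 4.3. Proof of Theorem 1.1

*Step 1: zero diffusivity.* Let $N=|k|$ be large, and put $\gamma=\delta_0/(d+2M+3)$ and $\tau=N^{-\gamma}$. Fix a smooth $\phi\ge0$ of integral one, supported in the unit ball. Let
$$H(\xi)=\tau^{-d}\phi\big((\xi-\bar k)/\tau\big).$$
Then $\|H\|\le C\tau^{-d-2M-2}$ and $c_H=\nu(\bar k)/\lambda+O(\tau)$. Moreover,
$$\sum_lH(l/N)=N^d\big(1+O((\tau N)^{-1})\big).$$
Every $l$ with $H(l/N)\neq0$ is joined to $k$ by a lattice path of length $O(\tau N)$ that stays in $|\cdot|\ge N/2$. By Proposition 4.2 with $\varepsilon=\gamma/2$, such $l$ satisfy $|G_0(l)-G_0(k)|\le CN^{-d-\gamma/2}$. Proposition 4.1 now yields
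$$N^dG_0(k)\big(1+O(N^{\gamma-1})\big)=\frac\chi\lambda\,\nu(\bar k)+O(N^{-\gamma/2}).$$
This is part (1) for $\kappa=0$, with $\delta=\gamma/2$. The finitely many remaining $k$ are covered by (4.1). In particular $G_0\le Cw_{-d}$.

*Step 2: positive diffusivity.* Put
$$F=\beta_\kappa-\beta_0+(p_\kappa^*-p_0^*)G_0 .$$
By Lemma 2.2,
$$|F(k)|\le C|k|^{-d}\min(1,\kappa|k|^2)\le C\sqrt\kappa\,|k|^{1-d}.$$
We have $G_0-p_\kappa^*G_0=\beta_\kappa-F$. Apply $(p_\kappa^*)^n$ and sum over $n$. Proposition 3.4 with $\varepsilon=1$ shows that $(p_\kappa^*)^nG_0\to0$, and then that
$$|G_\kappa-G_0|=\Big|\sum_{n\ge0}(p_\kappa^*)^nF\Big|\le C\sqrt\kappa\,w_{1-d}$$
for small $\kappa$. This proves part (1).

*Step 3: the dissipation range.* Insert $G_\kappa\le C(w_{-d}+\sqrt\kappa\,w_{1-d})$ into $G_\kappa=\beta_\kappa+p_\kappa^*G_\kappa$. The last bound in (2.2) gives
$$G_\kappa(k)\le C|k|^{-d-2j}+C|k|^{-d}\big(1+\sqrt\kappa|k|\big)(\kappa|k|^2)^{-j-1}.$$
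This implies part (2). ∎

## 5. The decay rate

Write $q=q_*$, $h=h_{q_*}$ and $\ell=\frac12\ln(1/\kappa)$. For small real $t$ and any phase $\psi$, put
$$\rho(t)=\rho_*\big(1-\tfrac12\sigma^2t^2\big),\qquad Y=\operatorname{Im}\big(e^{i\psi}h_{q+it}\big).$$
Since $\Lambda'(q)=0$, Proposition 3.1 gives, uniformly in $\xi$ and $\psi$,
$$Y=\big(\sin(t\ln|\xi|+\psi)+O(t)\big)h,\qquad\mathcal LY=\rho(t)Y+O(t^3)h,\qquad\|Y\|_q\le C. \tag{5.1}$$
As in [GHL], we add multiples of other eigenfunctions to give the errors a definite sign. All cutoffs below are smooth functions of $\ln|\xi|$ with values in $[0,1]$ and transitions of width one. Fix $\eta\in(0,1)$; constants may depend on it.

### 5.1. The lower bound

**Lemma 5.1.** *For small $\kappa>0$ we have $\rho_\kappa\ge\rho(t)$, where $t=(\pi+\eta)/\ell$.*

*Proof.* Let $a=\eta/(3\pi+3\eta)$. The interval $I=[a\ell,(1-2a)\ell]$ has length $\pi/t$. Take $\psi=-ta\ell$, so that the sine in (5.1) makes one positive arch as $\ln|\xi|$ runs through $I$.

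For a large constant $D_1$, the function $\Phi_0=Y+D_1th$ satisfies
$$(\mathcal L-\rho(t))\Phi_0=\big(\tfrac12D_1\rho_*\sigma^2t^3+O(t^3)\big)h\ge t^3h .$$
By (5.1) there is a constant $D_2$ such that, for small $\kappa$, we have $\Phi_0<0$ whenever the distance from $\ln|\xi|$ to $I$ lies in $[D_2,D_2+\ln K+1]$.

Multiply $\Phi_0$ by a cutoff that equals one up to distance $D_2+\ln K$ and vanishes beyond $D_2+\ln K+1$. Call the result $\Phi$. Where $\Phi(k)>0$, we have $\mathcal L\Phi(k)=\mathcal L\Phi_0(k)$ and
$$|k|^{-1/2}+\kappa|k|^2\le Ce^{-a\ell/2}=o(t^3).$$
So (3.3) gives $p_\kappa\Phi\ge\rho(t)\Phi$ at these points. Hence the positive part satisfies $p_\kappa\Phi_+\ge\rho(t)\Phi_+$ everywhere. It is bounded and non-zero on $\mathbb Z^d_*$, so $\rho_\kappa\ge\rho(t)$. ∎

### 5.2. The upper bound

**Lemma 5.2.** *Let $t=(\pi-\eta)/\ell$. There is $D$ with the following property. If $\rho_\kappa>\rho(t)+Dt^3$ along a sequence $\kappa\to0$, then every limit point of $\rho_\kappa$ along that sequence belongs to $\mathcal E$.*

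*Proof.* Take $\psi=\eta/3$ and $\ell_1=(1+\frac\eta{3\pi})\ell$. For $0\le\ln|\xi|\le\ell_1$, the argument of the sine in (5.1) lies in $[\eta/3,\pi-\eta/3]$. Thus $Y\ge ch$ there.

Let $\zeta$ be a cutoff that equals one for $\ln|\xi|\le\ell_1-1$ and vanishes for $\ln|\xi|\ge\ell_1$. Put
$$\Phi=\zeta Y+(1-\zeta)h-a\,h_{q-1/4}.$$
We fix $a>0$ so small that $\Phi\asymp h$ on $\mathbb Z^d_*$, uniformly in $\kappa$. Note that $\|\Phi\|_q\le C$.

Suppose $|k|\le e^{\ell_1-1}/K$. Since $e^{\Lambda(q-1/4)}>\rho_*$, we get
$$\mathcal L\Phi(k)\le\rho(t)\Phi(k)+Ct^3h(k)-c|k|^{q-1/4}.$$
In this range $\sqrt\kappa\le|k|^{-1/2}$, so the error in (3.4) is $O(|k|^{q-1/2})$. The last term absorbs it once $|k|\ge R$, with $R$ independent of $\kappa$.

If instead $|k|>e^{\ell_1-1}/K$, then (2.2) gives $p_\kappa\Phi\le C(\kappa|k|^2)^{-1}\Phi=o(1)\Phi$. Altogether, for some $D$ and all small $\kappa$,
$$p_\kappa\Phi\le\big(\rho(t)+Dt^3\big)\Phi\qquad\text{on }|k|\ge R. \tag{5.2}$$

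By (2.2), $p_\kappa$ is a norm limit of finite-rank operators on $\ell^\infty$. So it has an eigenvector $V_\kappa\ge0$ with eigenvalue $\rho_\kappa$. Again by (2.2), $V_\kappa$ decays faster than any power of $|k|$. Normalize it so that $\max V_\kappa/\Phi=1$.

At a maximum point we have $\rho_\kappa\Phi=p_\kappa V_\kappa\le p_\kappa\Phi$. If $\rho_\kappa>\rho(t)+Dt^3$, then (5.2) forces this point to lie in $|k|<R$.

Pass to a subsequence along which $\rho_\kappa\to\rho\ge\rho_*$ and $V_\kappa\to V$ pointwise. Then $V\ne0$ and $0\le V\le Ch$. By (2.2) and dominated convergence, $p_0V=\rho V$. ∎

### 5.3. Global modes

**Lemma 5.3.** *If $\rho\in\mathcal E$ and $\rho>\rho_*$, then $\liminf_{\kappa\to0}\rho_\kappa\ge\rho$.*

*Proof.* Let $V$ be a corresponding global mode, and put $v=\limsup_{|k|\to\infty}V(k)/h(k)$. On $|l|<|k|^{1/2}$ we have $V(l)\le C|k|^{1/2}w_{q-1}(l)$. By (2.2), these $l$ contribute $O(|k|^{q-1/2})$ to $p_0V(k)$. Since $p_0h=(\rho_*+o(1))h$ at infinity, it follows that $\rho v\le\rho_*v$. Hence $v=0$.

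Choose $R$ such that $p_0h\le\rho h$ on $|k|\ge R$, and let $\rho'<\rho$ be positive. For small $\varepsilon>0$, the function $V_\varepsilon=(V-\varepsilon h)_+$ is non-zero and has finite support. It satisfies
$$p_0V_\varepsilon\ge\rho V-\varepsilon\,p_0h .$$
At points of its support with $|k|\ge R$, the right side is at least $\rho V_\varepsilon$. At the finitely many points with $|k|<R$ and $V(k)>0$, it exceeds $\rho'V$ if $\varepsilon$ is small. Thus $p_0V_\varepsilon>\rho'V_\varepsilon$ on the finite support of $V_\varepsilon$. By (2.2) this persists for $p_\kappa$ when $\kappa$ is small, so $\rho_\kappa\ge\rho'$. ∎

*Proof of Theorem 1.2.* Let $\bar\rho=\sup(\mathcal E\cup\{\rho_*\})$. Proposition 3.4 with $\varepsilon=-q_*$ shows that $\bar\rho<1$. Lemmas 5.1 and 5.3 give $\liminf\rho_\kappa\ge\bar\rho$, and Lemma 5.2 gives $\limsup\rho_\kappa\le\bar\rho$. If $\bar\rho>\rho_*$, Lemma 5.2 also shows that $\bar\rho\in\mathcal E$. This proves the existence of the limit and part (2).

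If $\mathcal E=\emptyset$, Lemmas 5.1 and 5.2 give, for each $\eta\in(0,1)$ and all small $\kappa$,
$$\rho\Big(\frac{\pi+\eta}\ell\Big)\le\rho_\kappa\le\rho\Big(\frac{\pi-\eta}\ell\Big)+O(\ell^{-3}).$$
Since $\ell^2=\frac14\ln^2\kappa$, part (1) follows. ∎

**Example 5.4.** Let $u$ satisfy (H1)–(H3), and replace it by $j^{-1}u(t,jx)$ with $j\in\mathbb N$. These hypotheses, the matrices $A_\omega$ and the value $\rho_*$ are unchanged. Particles now move by $O(1/j)$ in one period, so $p_0(k,k)\ge1-C/j$ when $|k|=1$. Since $\rho_\kappa\ge p_\kappa(k,k)$, the limit of $\rho_\kappa$ exceeds $\rho_*$ for large $j$. The decay in such a flow is therefore globally controlled. ∎
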